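\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf Regularity of holomorphic vertex operator algebras\\[2mm] of moderate growth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A vertex operator algebra is \emph{rational} if its admissible modules are completely reducible, and \emph{regular} if each of its weak modules is a direct sum of simple ordinary modules. Dong, Li and Mason [DLM1] proved regularity for the moonshine module and for the standard lattice, affine and Virasoro examples. They conjectured that rationality always implies regularity. For vertex operator algebras of CFT type this is equivalent, by [L] and [ABD], to Zhu's conjecture [Z] that rationality implies $C_2$-cofiniteness.

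Rationality is known to imply finite generation [DZ]. Sun and Yang [SY1] proved the conjecture, by classification, for algebras generated in weight one and for algebras strongly generated in weight two. The recent work on orbifolds in [R] and [SY2] takes $C_2$-cofiniteness of the ambient algebra as its input when it establishes regularity. So do the theorems of [Z] and [DLM3] on convergence and modular invariance of trace functions.

We do not prove the conjecture in full. We prove it for holomorphic vertex operator algebras under a growth condition which involves neither strong generators nor unitarity. As in [DLM1], \emph{holomorphic} means rational with the adjoint module as the only simple module; $C_2$-cofiniteness is not part of the definition. We call $V$ \emph{moderate} if
$$\log\dim V_n=o(n/\log n)$$
and its modes obey polynomial bounds for some choice of norms on the weight spaces. Our results, for $V$ of CFT type, are these.

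\begin{enumerate}
\item Rationality alone gives $\log\dim V_n=O(n)$ (Proposition \ref{pexp}). So the dimension condition above asks for an improvement by just over a logarithmic factor.
\item Every subquotient of a strongly finitely generated vertex algebra of CFT type is moderate (Proposition \ref{psfg}).
\item If $V$ is rational and moderate, then $\log\dim V_n=O(\sqrt n)$, and the modular transforms of the trace function of $V$ are linear combinations of the trace functions of simple modules (Theorem \ref{tmod}). In particular, polynomial bounds exclude intermediate growth such as $\exp(n^{2/3})$.
\item A holomorphic $V$ is regular if and only if it is moderate (Theorem \ref{tmain}).
\end{enumerate}

By 2 and 4, no holomorphic counterexample to the conjecture can be obtained from a strongly finitely generated vertex algebra of CFT type by taking graded subalgebras and quotients. This covers fixed points of arbitrary groups, commutants and kernels of screening operators, whether or not they are known to be strongly finitely generated.

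Without $C_2$-cofiniteness, Zhu's equations on the torus form an infinite system. Its solutions need not be determined by their asymptotic behavior at the cusp. The main step is a quasi-analyticity result (Lemma \ref{lflat}) showing that the solutions we need are so determined. Regularity then follows from the valence formula for modular forms.

We use Zhu's recursion formulas and his analysis of leading terms [Z]. Our polynomial bounds are those of [CKLW] with the inner product dropped. The polynomial satisfied by the conformal vector in Zhu's algebra was exploited in [DZ]. A link between modular forms and relations modulo $C_2(V)$ appears in [GK].

Section 2 treats growth, Section 3 modular invariance and Section 4 regularity. For the basic theory we refer to [FHL] and [DLM1].

\section{Growth of vertex operator algebras}

All vertex algebras are over $\C$ and of CFT type: $V=\bigoplus_{n\ge0}V_n$ with $V_0=\C\one$ and $\dim V_n<\infty$. Put $V_{\le w}=\bigoplus_{n\le w}V_n$. For $a\in V$ let
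$$a(t,s):V_s\to V_t$$
be the corresponding component of $Y(a,1)$, and let $o(a)$ be the operator acting on each $V_n$ as $a(n,n)$. The letter $C$ denotes a constant which may change from line to line. We use the Jacobi identity in the form
\begin{equation}\label{jac}
\sum_{i\ge0}\binom mi(a_{l+i}b)_{m+p-i}
=\sum_{i\ge0}(-1)^i\binom li\bigl(a_{l+m-i}b_{p+i}-(-1)^lb_{l+p-i}a_{m+i}\bigr).
\end{equation}

Let $V$ be a vertex operator algebra of central charge $c$, and put $\tom=\omega-\frac c{24}\one$. For homogeneous $a$ set
$$a*b=\Res_x\frac{(1+x)^{\wt a}}{x}Y(a,x)b,\qquad
a\circ b=\Res_x\frac{(1+x)^{\wt a}}{x^2}Y(a,x)b .$$
The vectors $a\circ b$ span $O(V)$, and $A(V)=V/O(V)$ is an associative algebra under $*$ in which $\tom$ is central [Z].

Suppose that $V$ is rational. Then $A(V)$ is finite-dimensional and semisimple, and its simple modules are the top levels of the simple $V$-modules ([Z], [DLM2]). Hence the minimal polynomial $P(x)=\sum p_jx^j$ of $\tom$ in $A(V)$ has simple roots. Put $e_0=\one$ and $e_{j+1}=e_j*\tom$. Then there is a finite relation
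\begin{equation}\label{rel}
\sum_jp_je_j=\sum_i a^i\circ b^i .
\end{equation}

\begin{prop}\label{pexp}
If $V$ is rational then $\dim V_n\le C^n$ for some $C$.
\end{prop}

\pf Let $F$ be the finite set of homogeneous components of $\tom$ and of the vectors $e_j,a^i,b^i$ in (\ref{rel}). Put $J_n=\sum_{a\in F}\sum_{s<n}a(n,s)V_s$. For $a,b\in F$, apply (\ref{jac}) with $m=\wt a$ and $l=-1,-2$. It shows that $o(a*b)-o(a)o(b)$ and $o(a\circ b)$ map $V_n$ into $J_n$.

Since $o(\tom)=n-c/24$ on $V_n$, relation (\ref{rel}) gives $P(n-c/24)V_n\subseteq J_n$. So $\dim V_n\le|F|\sum_{s<n}\dim V_s$ for all large $n$. \qed

\begin{de}\label{dmod}
A vertex algebra $V$ has \emph{polynomial bounds} if there are norms on the spaces $V_n$ such that, for each $a\in V$, some $d$ satisfies
$$\|a(t,s)\|\le(2+s+t)^d\quad\mbox{for all } s,t.$$
It is \emph{moderate} if in addition $\log\dim V_n=o(n/\log n)$.
\end{de}

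A \emph{subquotient} of a vertex algebra $W$ is a quotient of a graded vertex subalgebra of $W$ by a graded ideal, with the inherited grading. Subquotients of moderate vertex algebras are moderate: use the restricted and quotient norms.

\begin{prop}\label{psfg}
A strongly finitely generated vertex algebra $W$ is moderate. Hence so is every subquotient of $W$.
\end{prop}

\pf Let $S$ be a finite set of homogeneous strong generators, with weights between $1$ and $H$. The ordered monomials in their negative modes span $W$ [KL]. So $\dim W_n$ is at most the coefficient of $q^n$ in $\prod_{m\ge1}(1-q^m)^{-|S|}$, which is $e^{O(\sqrt n)}$. It remains to find the norms.

Call a product of modes of elements of $S$ a \emph{valley} if it first applies modes which do not raise the weight and then modes which strictly raise it. Its \emph{size} is the sum of the weights of the generators that occur.

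\medskip
{\bf Claim 1:} {\em For homogeneous $v\in W$ there is $d$ such that $v(t,s)$ is a linear combination of valleys of size at most $\wt v$, with coefficients whose absolute values sum to at most $(2+s+t)^d$.}

We use induction on $\wt v$, and may assume $v=a_lb$ with $a\in S$ and $l<0$. Take $m=\wt a-1$ in (\ref{jac}). The terms with $i>0$ on the left involve fixed vectors of smaller weight. On the right, $a_{l+m-i}$ strictly raises the weight and $a_{m+i}$ does not raise it. Only $i\le s+t$ contribute, and $|\binom li|\le(1+i)^{|l|}$. The claim follows.

\medskip
Put $\lambda(n)=(n+K)^\kappa$, with $K\ge2H^2$ and $\kappa\ge1$ to be chosen. Set $\|\one\|=1$. For $n>0$, strong generation says that $W_n$ is the sum of the spaces $b(n,n-m)W_{n-m}$ with $b\in S$ and $m\ge\wt b$. Define recursively
$$\|w\|=\inf\Bigl\{\sum_{b,m}\lambda(n)^{\wt b}\|w_{b,m}\| \ :\ w=\sum_{b,m}b(n,n-m)w_{b,m}\Bigr\}.$$

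{\bf Claim 2:} {\em For suitable $K$ and $\kappa$ we have $\|a(t,s)\|\le\lambda(N)^{\wt a}$ for all $a\in S$, where $N=\max(s,t)$.}

We use induction on $N$. Let $\rho\ge1$ be minimal such that the bound holds at $N$ with an extra factor $\rho$. Put $X=N+K$ and $\alpha=\wt a$. If $t-s\ge\alpha$, the bound holds by definition. If $t-s<\alpha$ and $s=0$, the operator is zero. So assume $t-s<\alpha$ and $s>0$.

Let $A$ be the mode of $a$ in question. Let $B$ be a mode of $b\in S$ raising the weight by $m\ge\beta=\wt b$, and let $w\in W_{s-m}$. We must compare $ABw=BAw+[A,B]w$ with
$$\Theta=\lambda(N)^\alpha\lambda(s)^\beta\|w\|.$$

By induction $\|BAw\|\le\lambda(t)^\beta\lambda(N-m)^\alpha\|w\|$. If $t\le s$, this is at most $(1-1/X)\Theta$. If $t>s$, the logarithm of its ratio to $\Theta$ is at most
$$\kappa\beta\Bigl(\frac{\alpha-1}{X-H}-\frac\alpha X\Bigr)\le-\frac1{2X}.$$
In both cases $\|BAw\|\le(1-\frac1{4X})\Theta$.

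By the commutator formula and Claim 1, $[A,B]$ acts on $W_{s-m}$ as a combination of valleys of size at most $\alpha+\beta-1$. The absolute values of the coefficients sum to at most $X^{C_0}$, where $C_0$ depends only on $S$. Only the last factor of such a valley can involve $W_N$. Since $\lambda(N)\le2^\kappa\lambda(s)$, we get
$$\|[A,B]w\|\le\rho\,2^{\kappa H}X^{C_0-\kappa}\,\Theta .$$
Choose $\kappa=C_0+2$ and $K\ge8\cdot2^{\kappa H}$. Then
$$\rho\le\max\Bigl(1,\ 1-\frac1{4X}+\frac\rho{8X}\Bigr),$$
which forces $\rho=1$.

Claims 1 and 2 together give polynomial bounds for all vectors. \qed

\section{Modular invariance}

In this section $V$ is a rational and moderate vertex operator algebra, with simple modules $M^1,\dots,M^r$.

We recall some material from [Z, Sections 4 and 5]; see also [DLM3]. None of it depends on $C_2$-cofiniteness. Put
$$Y[a,z]=Y(e^{zL(0)}a,e^z-1)=\sum a[p]z^{-p-1}.$$
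Then $(V,Y[\ ,\ ],\one,\tom)$ is a vertex operator algebra with grading operator
\begin{equation}\label{L0}
L[0]=L(0)+\sum_{j\ge1}\frac{(-1)^{j-1}}{j(j+1)}L(j).
\end{equation}
Its weight spaces $V_{[n]}$ satisfy $\bigoplus_{n\le w}V_{[n]}=V_{\le w}$. For a Laurent series $f$ write
$$a\langle f\rangle=\Res_zf(z)Y[a,z].$$

For $\tau$ in the upper half-plane put $q=e^{2\pi i\tau}$ and $\theta=q\,d/dq$. Define
$$h_q(z)=\frac{e^z}{e^z-1}-\sum_{n\ge1}\frac{q^n(e^{nz}-e^{-nz})}{1-q^n}
=\frac1z+\frac12-\sum_{l\ge1}E_{2l}(\tau)z^{2l-1}$$
and $g_q=-\partial_zh_q$. The $E_{2l}$ are Eisenstein series, and $\wp=g_q-E_2$ is the Weierstrass function of the lattice $2\pi i(\Z+\Z\tau)$. Note that
$$a*b=a\langle h_0\rangle b,\qquad a\circ b=a\langle g_0\rangle b.$$

A \emph{block} is a function $\varphi(v,\tau)$, linear in $v\in V$ and holomorphic in $\tau$, such that
\begin{equation}\label{block}
\varphi(a[0]b)=0,\qquad\varphi(a\langle g_q\rangle b)=0,\qquad
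\theta\varphi(v)=\varphi(\tom\langle h_q\rangle v).
\end{equation}
Replacing $a$ by $L[-1]^ja$ shows that the second equation also holds for each $z$-derivative $g_q^{(j)}$. The group $SL_2(\Z)$ acts on blocks by
$$(\varphi|\gamma)(v,\tau)=J(\gamma,\tau)^{-n}\varphi(v,\gamma\tau),\qquad v\in V_{[n]},$$
where $J$ is the usual automorphy factor. For an ordinary module $M$, the formal series $Z_M(v,\tau)=\tr_Mo(v)q^{L(0)-c/24}$ satisfies (\ref{block}).

Since $V$ is moderate, $Z=Z_V$ converges on the upper half-plane and is a block. Let $\mathcal B$ be the linear span of the blocks $Z|\gamma$.

\begin{de}\label{dtame}
A family of operators $K(q)$ on $V$, $|q|\le e^{-2\pi}$, is \emph{tame} if there are a finite set $F$ of $L[0]$-homogeneous vectors and an integer $D$ with the following property. For each $w\ge2$, the restriction of $K(q)$ to $V_{\le w}$ is a linear combination of products of at most $D$ operators $a[p]$ with $a\in F$ and $p\ge-1$, and the absolute values of the coefficients sum to at most $w^{Dw}$.
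\end{de}

Sums and products of tame families are tame. For fixed $v$, the vector $K(q)v$ is a combination of finitely many fixed vectors with bounded coefficients.

\begin{lem}\label{lode}
There is a tame family $K(q)$ such that every block satisfies
$$P(\theta)\varphi(v,\tau)=q\,\varphi(K(q)v,\tau)\qquad(v\in V,\ \operatorname{Im}\tau\ge1).$$
\end{lem}

\pf Put $H_q=\tom\langle h_q\rangle$. The function $h_q-h_0$ and its $\theta$-derivatives are holomorphic and $O(q)$ on $|z|\le2$. By Cauchy's estimates, $H_q$, $(H_q-H_0)/q$ and $\theta^jH_q/q$ for $j\ge1$ are tame.

By (\ref{block}) we have $\theta^j\varphi(v)=\varphi(A_jv)$, where $A_0=1$ and $A_{j+1}=\theta A_j+H_qA_j$. Hence $A_j$ is $H_0^j$ plus $q$ times a tame family.

Call an operator $N$ \emph{negligible} if there is a tame $K$ such that $\varphi(Nv)=q\varphi(K(q)v)$ for all blocks $\varphi$ and all $v$. If $N$ is negligible, so is $NH_0$. We must show that $P(H_0)$ is negligible.

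Put $\Lambda(a)=a\langle h_0\rangle$, so that $H_0=\Lambda(\tom)$. For $f=g_0$ or $f=h_0$, the Jacobi identity gives
\begin{equation}\label{iter}
\Lambda(a\langle f\rangle b)=\sum_{m\ge0}\frac1{m!}\Bigl(a\langle f^{(m)}\rangle\,b\langle(-z)^mh_0\rangle
-b\langle f^{(m)}(-z)h_0(z)\rangle\,a[m]\Bigr).
\end{equation}
On $V_{\le w}$ only $m\le w+C$ contribute.

The function $f^{(m)}(-z)h_0(z)$ is rational in $x=e^z$ and vanishes at $x=0$ and $x=\infty$. Its only pole is at $x=1$, of order at most $m+3$. Such functions form a space of dimension $m+2$, with basis $g_0^{(j)}$ for $0\le j\le m+1$. The principal part of $g_0^{(j)}$ is $\pm(j+1)!\,z^{-j-2}$. So the coefficients in this basis are $w^{O(w)}$.

When $f=h_0$, the first term with $m=0$ in (\ref{iter}) is $\Lambda(a)\Lambda(b)$. Apart from this term, the right side is a combination, with coefficients $w^{O(w)}$, of operators
$$u\langle g_0^{(j)}\rangle\,u'[p],\qquad u,u'\in\{a,b\},\quad 0\le j\le w+C,\quad -1\le p\le w+C.$$
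Inside a block we may replace $g_0^{(j)}$ by $(g_0-g_q)^{(j)}$. This is a power series whose coefficient of $z^k$ is $O(|q|(j+k+1)!)$.

Therefore $\Lambda(a\circ b)$ and $\Lambda(a*b)-\Lambda(a)\Lambda(b)$ are negligible for any fixed $a$ and $b$. By induction $\Lambda(e_j)-H_0^j$ is negligible. Relation (\ref{rel}) now shows that $P(H_0)$ is negligible. \qed

\begin{lem}\label{lcardy}
We have $\dim V_n\le e^{C\sqrt n}$ for some $C$.
\end{lem}

\pf For $t\ge1$ put $\chi(t)=\sum_n\dim V_n\,e^{-2\pi n/t}$. For each $d\ge1$ we claim that
$$\sum_n\dim V_n\,(2+2n)^de^{-2\pi n/t}\le C_d\,e^t\chi(t).$$
The terms with $n\le e^{t/d}$ satisfy this bound. For large $n>e^{t/d}$ we have $\log\dim V_n\le n/(d\log n)\le n/t$. So the remaining terms contribute only $O(t^{d+1})$.

Let $\varphi(v,\tau)=\tau^{-n}Z(v,-1/\tau)$ for $v\in V_{[n]}$, and put $N(t)=\varphi(\one,it)=e^{\pi c/12t}\chi(t)$. By the claim and the polynomial bounds,
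$$|\varphi(v,it)|\le C_v\,e^t|N(t)|\quad\mbox{for every }v.$$
Lemma \ref{lode} gives $P(-\frac1{2\pi}\frac d{dt})N=\varepsilon(t)N$ with $\varepsilon(t)=O(e^{(1-2\pi)t})$. This is a linear differential equation with bounded coefficients. Hence $\chi(t)\le e^{Ct}$ by Gronwall's inequality. Take $t=\sqrt n$. \qed

Let $F$ and $D$ be as in Definition \ref{dtame} for the family in Lemma \ref{lode}. For an $L[0]$-homogeneous vector $v$, let $\mathcal W_k(v)$ be the set of vectors obtained from $v$ by applying at most $Dk$ operators $a[p]$ with $a\in F$ and $p\ge-1$. These vectors are $L[0]$-homogeneous of weight $O(k)$.

\begin{lem}\label{lbound}
For $\varphi\in\mathcal B$ there is $A$, independent of $v$, such that
$$|\varphi(u,\tau)|\le\exp\Bigl(C_vk^3+A\,\frac{|\tau|^2}{\operatorname{Im}\tau}\Bigr)
\qquad(k\ge1,\ u\in\mathcal W_k(v),\ \operatorname{Im}\tau\ge1).$$
\end{lem}

\pf Say that $u$ has \emph{bound} $(B,d)$ if each $L(0)$-homogeneous component $u'$ of $u$ satisfies $\|u'(t,s)\|\le B(2+s+t)^d$. Suppose that $u\in V_{\le w}$ has bound $(B,d)$, where $w\ge2$. Let $a\in F$ and $p\ge-1$.

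For a homogeneous component $a'$ of $a$ we have
$$a'[p]=\Res_x(\log(1+x))^p(1+x)^{\wt a'-1}Y(a',x).$$
So $a[p]u$ is a combination of $O(w^2)$ vectors $a'_lu'$ with $-1\le l\le w+C$, and the coefficients are at most $C^w$.

Apply (\ref{jac}) with $m=0$. It expresses $(a'_lu')(t,s)$ as a sum of operators $a'(t,j)u'(j,s)$ and $u'(t,j)a'(j,s)$ with $j\le s+t+w+C$, and these coefficients are at most $2^{w+C}$. Hence $a[p]u$ has bound
$$(w^{C(w+d)}B,\ d+C),$$
with $C$ depending only on $F$. By iteration, each $u\in\mathcal W_k(v)$ has bound $(e^{O(k^3)},O(k))$.

We have $(2+2n)^d\le(Cd)^{2d}e^{\sqrt n}$. Lemma \ref{lcardy} therefore gives
$$|Z(u,\tau)|\le\exp\bigl(C_vk^3+C|\tau|+C/\operatorname{Im}\tau\bigr)$$
on the whole upper half-plane, with $C$ independent of $v$. Finally, for fixed $\gamma$ and $\operatorname{Im}\tau\ge1$ we have $|J(\gamma,\tau)|\ge1$, $|\gamma\tau|=O(|\tau|)$ and $1/\operatorname{Im}\gamma\tau=O(|\tau|^2/\operatorname{Im}\tau)$. \qed

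Call a function of $t$ \emph{flat} if it is $O(e^{-\mu t})$ as $t\to\infty$ for every $\mu$.

\begin{lem}\label{lflat}
If $\varphi\in\mathcal B$ and $\varphi(v,it)$ is flat for every $v$, then $\varphi=0$.
\end{lem}

\pf On the imaginary axis, $P(\theta)$ is a constant multiple of a product of operators $\frac d{dt}+\alpha$. Increase the constant $A$ of Lemma \ref{lbound} so that $-A+2\pi\Z$ contains none of the numbers $\operatorname{Re}\alpha$.

Let $\mu\in-A+2\pi\Z_{\ge0}$. Suppose that $f$ is flat and $|f'+\alpha f|\le Be^{-\mu t}$ for $t\ge2$. Then
\begin{equation}\label{first}
|f(t)|\le C\,(B+|f(2)|)\,e^{-\mu t}\qquad(t\ge2),
\end{equation}
with $C$ independent of $\mu$. To see this, integrate from $\infty$ if $\mu>\operatorname{Re}\alpha$, and from $2$ if $\mu<\operatorname{Re}\alpha$.

Fix a homogeneous $v$ and $k\ge2$. For $0\le j\le k$ put
$$m_j=\sup\bigl\{|\varphi(u,it)|\,e^{(2\pi(k-j)-A)t}\ :\ u\in\mathcal W_j(v),\ t\ge2\bigr\}.$$
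Lemma \ref{lbound} gives $m_k\le e^{Ck^3}$. For $j<k$ and $u\in\mathcal W_j(v)$, Lemma \ref{lode} gives
$$|P(\theta)\varphi(u,it)|\le k^{Ck}\,m_{j+1}\,e^{-(2\pi(k-j)-A)t}.$$

The $\theta$-derivatives of $\varphi(u)$ are flat by (\ref{block}). Those of order less than $\deg P$ are at most $e^{Ck^3}$ at $t=2$, by Lemma \ref{lbound} and Cauchy's estimates. Applying (\ref{first}) once for each factor of $P(\theta)$, we obtain
$$m_j\le k^{Ck}m_{j+1}+e^{Ck^3}.$$
Hence $m_0\le e^{Ck^3}$. In other words,
$$|\varphi(v,it)|\le\exp\bigl(Ck^3+(A-2\pi k)t\bigr)\qquad\mbox{for all }k,t\ge2,$$
with $C$ independent of $k$ and $t$. Taking $k=\lfloor t^{1/3}\rfloor$ gives $|\varphi(v,it)|\le\exp(-t^{4/3})$ for large $t$.

By Lemma \ref{lbound}, $\varphi(v,i+i\zeta)$ has exponential type in the sector $|\arg\zeta|\le2\pi/5$. So for large $A'$ the function
$$G(s)=\exp(-A's^{4/5})\,\varphi(v,i+is^{4/5})$$
is bounded on $\operatorname{Re}s\ge0$. It is flat on the positive real axis because $\frac43\cdot\frac45>1$.

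For any $\mu>0$, the Phragm\'en--Lindel\"of principle in the two quadrants shows that $e^{\mu s}G(s)$ is bounded. It is then bounded by its supremum on the imaginary axis, which does not depend on $\mu$. Letting $\mu\to\infty$ gives $G=0$. \qed

\begin{thm}\label{tmod}
Let $V$ be a rational and moderate vertex operator algebra of CFT type, with simple modules $M^1,\dots,M^r$. Then:

{\rm(1)} $\log\dim V_n=O(\sqrt n)$.

{\rm(2)} The modular transforms of $Z_V$ span a space of dimension at most $r$.

{\rm(3)} Each of them has a convergent $q$-expansion, which is a linear combination of the formal series $Z_{M^i}$ with coefficients independent of $v$.
\end{thm}

\pf Part (1) is Lemma \ref{lcardy}.

For (2), let $0\ne\varphi\in\mathcal B$ and work on the imaginary axis, where $q=e^{-2\pi t}$. Let $\nu(\varphi)$ be the supremum of the real $\mu$ such that $\varphi(v)=O(q^\mu)$ for all $v$. It is finite by Lemmas \ref{lbound} and \ref{lflat}.

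Write $\nu=\nu(\varphi)$. Lemma \ref{lode} gives $P(\theta)\varphi(v)=O(q^{\nu+1/2})$. As $P$ has simple roots, variation of constants gives
$$\varphi(v)=\sum_{P(\rho)=0,\ \operatorname{Re}\rho=\nu}\varphi_\rho(v)\,q^\rho+O(q^{\nu+\epsilon}).$$
Here $\epsilon>0$ does not depend on $v$, and the expansion may be differentiated once. By the definition of $\nu$, the functionals $\varphi_\rho$ are not all zero.

Taking leading terms in (\ref{block}) shows that $\varphi_\rho$ vanishes on $O(V)$ and on all $a[0]b$, and that $\varphi_\rho(\tom*v)=\rho\,\varphi_\rho(v)$. Recall that $a*b-b*a\equiv a[0]b$ modulo $O(V)$ [Z]. So $\varphi_\rho$ is a combination of the traces on the top levels of those $M^i$ whose lowest weight is $\rho+c/24$.

Thus $\nu$ defines a finite filtration of $\mathcal B$. The quotient at $\nu$ has dimension at most the number of $M^i$ whose lowest weight minus $c/24$ has real part $\nu$. This proves (2).

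For (3), note that $\tau\mapsto\tau+1$ acts on the finite-dimensional space $\mathcal B$. So each $\varphi\in\mathcal B$ is a finite sum of terms $\tau^jq^\beta f(v,q)$, with $f$ holomorphic on the punctured disc. By Lemma \ref{lbound}, the poles at $q=0$ have order bounded independently of $v$.

Lemma \ref{lode} holds equally for formal solutions of (\ref{block}) of this shape. So the argument for (2) identifies the leading terms with those of a combination of the $Z_{M^i}$. Subtract this combination and repeat. The process stops because $P$ has finitely many roots. \qed

\section{Holomorphic vertex operator algebras}

Now let $V$ be holomorphic and moderate. By Theorem \ref{tmod} we have $Z|\gamma=\sigma(\gamma)Z$ for a character $\sigma$ of $SL_2(\Z)$. Since $\sigma^{12}=1$, the central charge is rational.

We use the valence formula in the following form. Let $f\ne0$ be holomorphic on the upper half-plane, meromorphic at the cusp, and modular of weight $k$ with a character. Then its order in $q$ is at most $k/12$.

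The contragredient of $V$ is simple, hence isomorphic to $V$. So $V$ has a nondegenerate symmetric invariant bilinear form with $(\one,\one)=1$ [FHL]. Let $C_2(V)$ be the span of the vectors $a_{-2}b$; it contains all $a_{-m}b$ with $m\ge2$. Let $R=V/C_2(V)$, a graded commutative algebra with product $a_{-1}b$. Put
$$U=\bigoplus_nU_n=\{\xi\in V:(\xi,C_2(V))=0\}.$$

The space $U$ is the graded dual of $R$. The operator $L(2)$ preserves $U$ and is dual to multiplication by $\omega$. The operators $L(1)$ and $L(j)$ for $j\ge3$ vanish on $U$, because their adjoints map $V$ into $C_2(V)$. By (\ref{L0}), $L[0]=L(0)-\frac16L(2)$ on $U$. Therefore
\begin{equation}\label{hom}
e^{-L(2)/12}\,U_n\subseteq V_{[n]} .
\end{equation}

\begin{lem}\label{lvan}
If $\xi\in U_n$ and $s+t<n$, then $\xi(t,s)=0$.
\end{lem}

\pf Let $a\in V_t$ and $b\in V_s$. By skew symmetry and invariance,
$$(a,Y(\xi,x)b)=\bigl(Y(e^{-xL(1)}(-x^{-2})^{L(0)}b,-x^{-1})\,e^{xL(1)}a,\ \xi\bigr).$$
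The right side is a combination of numbers $(b'_pa',\xi)$ with $\wt a'\le t$ and $\wt b'\le s$. For $b'_pa'$ to have weight $n$ we need $p\le-2$, and then it lies in $C_2(V)$. \qed

\begin{lem}\label{lnil}
The image of $\omega$ in $R$ is nilpotent.
\end{lem}

\pf Suppose not. Since $R$ is graded, $1\notin(1-\omega)R$. So some linear functional on $R$ vanishes on $(1-\omega)R$ and takes the value $1$ at $1$. Its components of even weight give vectors $\xi_k\in U_{2k}$ with $\xi_0=\one$ and $L(2)\xi_k=\xi_{k-1}$.

Let $G_4$ and $G_6$ be the Eisenstein series of weights $4$ and $6$ with constant term $1$. Let $E$ be one of the weight $2$ meromorphic forms $G_6/G_4$ and $G_4^2/G_6$. Put
$$f^E_k=\sum_{j=0}^k\frac{(E/12)^j}{j!}\,Z(e^{-L(2)/12}\xi_{k-j})
=\sum_{j=0}^k\frac{((E-1)/12)^j}{j!}\,Z(\xi_{k-j}).$$
By (\ref{hom}), the first expression is modular of weight $2k$. By Lemma \ref{lvan} and $E=1+O(q)$, the second has order at least $k-c/24$.

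Multiplying by the $k$-th power of the denominator of $E$ gives a form which is holomorphic on the upper half-plane and has weight at most $8k$. The valence formula then shows that $f_k^E=0$ for $k>c/8$.

Hence, for both choices of $E$,
$$e^{x(E-1)/12}\sum_{k\ge0}Z(\xi_k)\,x^k$$
is a polynomial in $x$ with constant term $Z(\one)$. Choose $\tau$ where $G_4$, $G_6$ and $Z(\one)$ are nonzero, and divide one polynomial by the other. We find that
$$\exp\Bigl(\frac x{12}\Bigl(\frac{G_6}{G_4}-\frac{G_4^2}{G_6}\Bigr)\Bigr)$$
is a rational function of $x$. This is impossible, because $G_4^3-G_6^2$ has no zeros. \qed

\begin{lem}\label{lfin}
The space $R/\omega R$ is finite-dimensional.
\end{lem}

\pf Its graded dual is the kernel of $L(2)$ on $U$. Let $0\ne\xi\in U_n$ with $L(2)\xi=0$. We shall bound $n$. By (\ref{hom}) we have $\xi\in V_{[n]}$. Choose $u\in V_{[n]}$ with $(\xi,u)\ne0$, and put
\begin{align*}
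\Phi(z,\tau)={}&Z(\xi[-1]u)-\sum_{l\ge2}E_{2l}\,Z(\xi[2l-1]u)\\
&+\sum_{m\ge1}\frac{(-1)^{m-1}}{m!}\,\wp^{(m-1)}(z)\,Z(\xi[m]u).
\end{align*}
This is an elliptic function of $z$. With $J=J(\gamma,\tau)$ it satisfies
$$\Phi(z/J,\gamma\tau)=\sigma(\gamma)J^{2n}\Phi(z,\tau).$$

Put $x=e^z$ and expand $\wp$ in the region $1<|x|<|q|^{-1}$. Zhu's formula for two-point functions [Z, Section 4.3] gives
\begin{equation}\label{two}
\Phi(z,\tau)=q^{-c/24}\sum_{s,t\ge0}q^sx^{s-t}\,\tr_{V_s}\xi(s,t)\,u(t,s).
\end{equation}

Let $f_1,f_2,f_3$ be the values of $\Phi$ at the half-periods $\pi i$, $-\pi i\tau$ and $\pi i-\pi i\tau$. The modular group permutes these three functions transitively, up to the automorphy factor. So $f=f_1f_2f_3$ is modular of weight $6n$ with character $\sigma^3$. It is holomorphic on the upper half-plane and meromorphic at the cusp.

The coefficient of $q^{-c/24}$ in (\ref{two}) is the expansion of the rational function
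$$x^n\,(\one,Y(\xi,x)Y(u,1)\one)=\frac{(-x)^n}{(x-1)^{2n}}\,(\xi,u).$$
Here we used $L(1)\xi=0$ and $u\in V_{\le n}$. This function is nonzero at $x=-1$. Hence $f_1\ne0$, and so $f\ne0$.

For $f_2$ and $f_3$ we have $x=\pm q^{-1/2}$, so that $q^sx^{s-t}=\pm q^{(s+t)/2}$. By Lemma \ref{lvan}, both have order at least $n/2-c/24$. Thus $f$ has order at least $n-c/8$. The valence formula gives $n-c/8\le n/2$, which bounds $n$. \qed

\begin{thm}\label{tmain}
For a holomorphic vertex operator algebra $V$ of CFT type, the following are equivalent:

{\rm(1)} $V$ is regular.

{\rm(2)} $V$ is $C_2$-cofinite.

{\rm(3)} $V$ is a subquotient of a strongly finitely generated vertex algebra of CFT type.

{\rm(4)} $V$ is moderate.
\end{thm}

\pf For rational vertex operator algebras of CFT type, (1) and (2) are equivalent by [L] and [ABD]. A $C_2$-cofinite vertex operator algebra of CFT type is strongly finitely generated [GN], so (2) implies (3). Proposition \ref{psfg} shows that (3) implies (4).

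Assume (4). By Lemma \ref{lfin}, each $\omega^jR/\omega^{j+1}R$ is finite-dimensional. By Lemma \ref{lnil}, only finitely many of them are nonzero. Hence $R$ is finite-dimensional, which is (2). \qed

\begin{coro}
Let $V$ be a holomorphic vertex operator algebra of CFT type which is not regular. Then either $V$ has no polynomial bounds for any choice of norms, or there are $\delta,C>0$ such that
$$\delta n/\log n\le\log\dim V_n\le Cn$$
for infinitely many $n$.
\end{coro}

\pf Combine Theorem \ref{tmain} and Proposition \ref{pexp}. \qed

\begin{rem}
Section 3 applies to rational vertex operator algebras with any number of simple modules. The restriction to one module enters only in Section 4. Lemma \ref{lvan} concerns the action of $U$ on $V$ itself, and we have no corresponding statement for the other simple modules.
\end{rem}

By Theorem \ref{tmain}, the holomorphic case of the conjecture of [DLM1], in CFT type, is equivalent to the holomorphic case of the following growth statement.

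\begin{conj}
Every rational vertex operator algebra of CFT type is moderate.
\end{conj}

\end{document}
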